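# The topological classification of the limbs of the Mandelbrot set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dudko and Schleicher proved that two limbs of one hyperbolic component with equal denominators are homeomorphic by a map preserving periods. We decide exactly when two arbitrary limbs, of arbitrary components, are homeomorphic. The complete invariant is a finite word computed from the tuning decomposition. For example, the Mandelbrot set is homeomorphic to its own 1/2-limb, and the 1/2-limb and the 1/3-limb of the rabbit component are homeomorphic. We also classify the branches at Misiurewicz points, and we classify limbs up to period-preserving homeomorphism. Local connectivity of the Mandelbrot set is not assumed.

## 1. Introduction

Let $M$ be the Mandelbrot set and $H_0$ its main cardioid. Let $L_{p/q}(H)$ be the closed $p/q$-limb of a hyperbolic component $H$.

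### Known results

Branner and Douady [BD] embedded $L_{1/2}(H_0)$ into $L_{1/3}(H_0)$. Branner and Fagella [BF1, BF2] proved that $L_{p/q}(H_0)\cong L_{p'/q}(H_0)$, compatibly with the embedding in the plane. Riedl [R] and Jung [J] constructed further homeomorphisms between subsets of $M$ by surgery.

The most general result on whole limbs that I know is due to Dudko and Schleicher [DS, Main Theorem and §4]:

> If $H$ and $H'$ have the same internal address, in particular if $H=H'$, then there is a homeomorphism $L_{p/q}(H)\to L_{p'/q}(H')$ preserving periods of hyperbolic components.

These results give sufficient conditions only. In the dynamical plane, Duchesne and Tarocchi [DT] recently classified hyperbolic quadratic Julia sets up to homeomorphism.

### New results

Let $W(H)$ be the union of $\overline H$ and all its limbs, so $W(H_0)=M$. Write $*$ for tuning and $P_{p/q}$ for the satellite of $H_0$ at angle $p/q$. Then $L_{p/q}(H)=W(H*P_{p/q})$.

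A component is *prime* if its small copy of $M$ is maximal among proper copies. Every component is uniquely a product of primes, $H_0$ being the empty product. A prime is either primitive or one of the $P_{p/q}$.

Let $B(H)$ be the set of $q\ge3$ such that $H$ lies in a limb with denominator $q$ of some component. These are the denominators $\ge3$ in the angled internal address of $H$ [S3].

A *letter* is one of the following symbols:

- $[A]$, where $A\subset\{3,4,\dots\}$ is finite and nonempty. Its *support* is $A$.
- $\langle q\rangle$, where $q\ge3$. Its support is $\{q\}$.

The letters $[\{q\}]$ and $\langle q\rangle$ are different. A finite word is *reduced* if its letters have disjoint supports. For a set $S$, the word $w\setminus S$ is obtained from $w$ by removing $S$ from all supports and erasing the letters whose support becomes empty.

For a prime $P$, let $\ell(P)$ be the empty word if $B(P)=\emptyset$. Otherwise let $\ell(P)=[B(P)]$ if $P$ is primitive, and $\ell(P)=\langle q\rangle$ if $P=P_{p/q}$. Define a reduced word $\sigma(H)$ by
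$$\sigma(H_0)=\emptyset,\qquad \sigma(G*P)=\big(\sigma(G)\setminus B(P)\big)\,\ell(P)\quad(P\text{ prime}).$$

**Theorem A.** *$W(H)$ and $W(H')$ are homeomorphic if and only if $\sigma(H)=\sigma(H')$. The homeomorphism can then be chosen to preserve multipliers on all hyperbolic components. Every reduced word occurs as some $\sigma(H)$.*

*In particular, a complete topological invariant of the limb $L_{p/q}(H)$ is the word $\sigma(H)$ if $q=2$, and the word $(\sigma(H)\setminus\{q\})\langle q\rangle$ if $q\ge3$.*

Comparing words gives the following.

**Corollary.**

1. *$M$ is homeomorphic to $L_{1/2}(H_0)$, and to the 1/2-limb of every real hyperbolic component.*
2. *Two limbs of $H$ with denominators $q<q'$ are homeomorphic if and only if $q=2$ and $\sigma(H)$ ends in $\langle q'\rangle$. This never happens for $H_0$, but $L_{1/2}(P_{1/3})\cong L_{1/3}(P_{1/3})$.*
3. *For $q\ge3$, we have $L_{p/q}(H)\cong L_{1/q}(H_0)$ if and only if $B(H)\subset\{q\}$.*

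A *branch* at a Misiurewicz point $m$ is a component of $M\setminus\{m\}$ not containing $H_0$. In §4 we attach to $m$ a *state*, which consists of a reduced word and a finite set.

**Theorem B.** *The closures of a branch at $m$ and of a branch at $m'$ are homeomorphic if and only if $m$ and $m'$ have the same state. In particular, all branches at one Misiurewicz point are homeomorphic.*

**Theorem C.** *There is a period-preserving homeomorphism $L_{p/q}(H)\to L_{p'/q'}(H')$ if and only if $q=q'$ and $H,H'$ have the same internal address.*

The "if" part of Theorem C is the theorem of [DS]; we prove the converse. We do not claim that our homeomorphisms extend to the plane.

The idea of replacing local connectivity by Yoccoz's theorem, the Decoration Theorem and canonical maps between small copies comes from [DS]. The back-and-forth argument in §5 is of the classical kind used for Ważewski dendrites; see [CD]. The work [DT] contains Julia set counterparts of Lemma 3 and of part of the cancellation rule in $\sigma$. The two classifications differ: by [DT], the centers of $P_{1/3}$ and $P_{1/3}*P_{1/2}$ have non-homeomorphic Julia sets, while these components have the same word.

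## 2. Background

Write $r_H$ for the root of $H$. A point $x$ *separates* $y$ from $z$ if $M\setminus\{x\}$ is the disjoint union of two relatively open sets, one containing $y$ and the other $z$.

Write $x\prec y$ if $x$ separates $y$ from $1/4$, or if $x=1/4\ne y$. As in any continuum, this is a strict partial order in which the predecessors of a point form a chain. A connected set containing $y$ and $z$ contains every point separating them.

We use the following known facts.

**(F1) Rays and limbs** [DH1, Hu, M1, S1]. Let $x$ be a Misiurewicz point or a root other than $1/4$. Each sector between the parameter rays landing at $x$ contains exactly one component of $M\setminus\{x\}$. The number of these rays is the *valence* of $x$; it is 2 for a root. At a Misiurewicz point their angles are those of the dynamic rays landing at the critical value.

We have $W(H)=\{y:r_H\preceq y\}$. The limbs of $H$ are disjoint, each meets the closed disc $\overline H$ only in its own root, and their diameters tend to zero. Both centers and Misiurewicz points accumulate at every point of $\partial M$.

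**(F2) Branch Theorem** [DH1; S1, Theorem 2.2]. Two incomparable Misiurewicz points lie in different branches at some Misiurewicz point, or in different limbs of some hyperbolic component.

**(F3) Tuning** [DH2, Ha, M1, S2]. The tuning map $\tau_H$ is a homeomorphism from $M$ onto the *copy* $M_H\subset W(H)$. We count $M$ itself as a copy. We have $G*H=\tau_G(H)$ and $\tau_{G*H}=\tau_G\tau_H$. Tuning preserves multipliers, and both it and its inverse preserve Misiurewicz points. A hyperbolic component whose closure meets $M_H\setminus\{r_H\}$ has the form $H*K$.

Two copies are nested or disjoint. A root or a Misiurewicz point lies in only finitely many copies. For $X=M_H$ we also write $\tau_X$ and $r_X$.

The *tips* of $M$ are the landing points of the rays with nonzero dyadic angles. They are Misiurewicz points of valence 1 and lie in no proper copy. Their images under $\tau_X$ are the *tips of $X$*.

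The components of $W(H)\setminus M_H$ are the branches at the tips of $M_H$. Let $H=G*P$ with $P$ prime. If $P$ is primitive, so is $H$, and the tips of $M_H$ have valence 2. If $P=P_{p/q}$, they have valence $q$.

**(F4) Decoration Theorem** [Du]. For a copy $X$ and $\varepsilon>0$, only finitely many components of $M\setminus X$ have diameter greater than $\varepsilon$.

**(F5) Trivial fibers** (Yoccoz; see [Hu, S1, S2]). Suppose that $x$ lies in only finitely many copies, $y\ne x$, and no root separates $x$ from $y$. Then $x$ and $y$ lie in the closure of one hyperbolic component.

In particular, suppose $x\prec y$, and either one of them is a Misiurewicz point or $y$ is a primitive root. Then some root $r$ satisfies $x\prec r\prec y$.

**(F6) Ray correspondence** [S1, Theorem 2.1]. Let $f_c(z)=z^2+c$ be postcritically finite. A pair of rational dynamic rays with a common landing point is *characteristic* if it separates $c$ from $0$ and from all other rays in its forward orbit. The characteristic pairs have exactly the same angles as the rational parameter ray pairs separating $c$ from $0$.

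A *corner* is the root of a limb with denominator $q\ge3$, and $q$ is its *denominator*.

**(F7) Orbit portraits** [M1]. Suppose a corner of denominator $q$ precedes a postcritically finite parameter $c$. Then the dynamic rays of $f_c$ in the orbit of its two angles land on a repelling cycle. Exactly $q$ rays land at each point of the cycle, and the first return map permutes them transitively. Every repelling cycle of $f_c$ with $q\ge3$ rays per point arises in this way from a unique corner.

### Consequences and notation

For a copy $X$, let $\rho_X:M\to X$ be the retraction that collapses each component of $M\setminus X$ to its point of attachment. It is continuous by (F4). Its fibers are connected, and they are single points except over the root and the tips.

It follows that $\tau_X$ is an order isomorphism onto $X$. For a Misiurewicz point $x$ that is not a tip, it induces a bijection between the branches at $x$ and those at $\tau_X(x)$.

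Let $B(x)$ be the set of denominators of the corners $r\preceq x$. Thus $B(H)=B(r_H)$. The corners in $X\setminus\{r_X\}$ are the images of the corners of $M$, with the same denominators. Hence
$$B(\tau_H(x))=B(H)\cup B(x).\tag{1}$$
In particular the total support of $\sigma(H)$ is $B(H)$.

We say that $y$ is *straight over* $x$ if $x\preceq y$ and no corner $r$ satisfies $x\prec r\preceq y$. In that case $B(y)=B(x)$.

## 3. Branch points and corners

A *branch point* is a Misiurewicz point of valence at least 3. The first lemma shows that this is a topological notion; compare [Lu, §3].

**Lemma 1.** *Let $C\subset M$ be a continuum or a point. Let $A_1,A_2$ be disjoint nonempty open subsets of $M$ that miss $C\cup\{1/4\}$. Suppose the boundary in $M$ of each $A_i$ is a single point of $C$. Then $C$ contains a Misiurewicz point or two distinct roots.*

*Consequently, $x$ is a branch point if and only if $M\setminus\{x\}$ is the union of three disjoint nonempty open sets.*

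*Proof.* The sets $\overline{A_i}$ and $M\setminus A_i$ are connected. Each $A_i$ meets $\partial M$, since a nonempty bounded open set in the plane has more than one boundary point. Choose Misiurewicz points $t_i\in A_i$. They are incomparable, because the sets $M\setminus A_i$ are connected. Apply (F2).

Suppose they lie in different branches at $y$. Since $M\setminus A_1$ contains $1/4$ and $t_2$, it contains $y$. Likewise $y\notin A_2$. The connected set $A_1\cup C\cup A_2$ contains $y$, so $y\in C$.

Suppose they lie in different limbs of $K$, with roots $r_1,r_2$. Then $M\setminus A_1$ contains the two points $r_K,r_2$ of $\overline K$. No point disconnects $\overline K$, so $\overline K$ misses $A_1$. Likewise it misses $A_2$. Since $r_1$ and $r_2$ separate $t_1$ from $t_2$, both lie in $C$.

For the last assertion, take $C=\{x\}$ and use (F1). ∎

**Lemma 2.**

(a) *A branch point $x$ of valence $v$ has $v\in B(x)$.*

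(b) *For postcritically finite $c$, the cycles in (F7) consist of branch points of the Hubbard tree. Only finitely many corners precede a given root or Misiurewicz point.*

(c) *$B(x)=\emptyset$ for real $x\in M$. The only tip $t$ with $B(t)=\emptyset$ is $-2$.*

(d) *Every branch at a Misiurewicz point $x$ contains a tip that is straight over $x$.*

(e) *Let $X$ be a copy and let $y$ be straight over $r_X$. If $y\notin X$, or if $y$ is a branch point, then $\tau_X(-2)\preceq y$.*

*Proof.* (a) The critical orbit of $f_x$ lands on a cycle with $v$ rays per point. Apply (F7).

(b) One point of the cycle separates $c$ from $0$, so the cycle lies in the Hubbard tree. The tree is forward invariant, and the local sectors at a point of the cycle are permuted transitively. So the tree has an arm in every sector. It has only finitely many branch points, which bounds the number of corners preceding $c$. For a root, apply this to the center of its component.

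(c) All predecessors of a real point lie in $[-2,1/4]$. No corner is real, because the unique non-repelling cycle of a real map has real multiplier.

Apply (F2) to $-2$ and another tip $t$. By (a), no branch point precedes $-2$. So the two tips lie in different limbs of one component. One of these limbs is rooted at a corner, and it must be the limb containing $t$.

(d) Let $d$ be the dyadic angle of least denominator in the sector of the branch, and let $t$ be its landing point. Suppose a corner $r$ satisfies $x\prec r\preceq t$. It is the root of a limb of a component $K$ lying in the branch.

Write the angles of $r_K$ in binary as $0.\overline a<0.\overline b$, where $a,b$ have equal length. Then $d$ is also the dyadic angle of least denominator between these two angles. So $d=0.u1$, where $u$ is the longest common prefix of $a$ and $b$.

By Douady's tuning formula [Do], the 1/2-limb of $K$ has angles $0.\overline{ab}$ and $0.\overline{ba}$. These enclose $d$. Thus $t$ lies in the 1/2-limb of $K$, a contradiction.

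(e) Put $a=\rho_X(y)\preceq y$. Then $B(\tau_X^{-1}a)=\emptyset$. If $a$ is a tip of $X$, then $a=\tau_X(-2)$ by (c). Otherwise $y=a$ is a branch point, and so is $\tau_X^{-1}a$, contrary to (a). ∎

The next lemma is the main dynamical input.

**Lemma 3.** *Let $P$ be a primitive prime, $v\in B(P)$, and $x\prec r_P$. Then there is a branch point $y$ of valence $v$ with $x\prec y\prec r_P$.*

*Proof.* By (F5) we may increase $x$ so that it is a root preceded by a corner of denominator $v$. Let $c$ be the center of $P$, let $f=f_c$, and let $\mathcal T$ be the Hubbard tree. The corner gives a cycle $O$ of branch points of $\mathcal T$, with $v$ rays at each point.

Let $\Omega$ be the Fatou component containing $c$. The critical tableau of $f$ is periodic. So the intersection of the Yoccoz puzzle pieces containing $c$ is the small filled Julia set of a simple renormalization of period greater than one [M2, §1, Lemma 2 and its proof]. Since $P$ is prime, this period is the period of $c$, and the intersection is $\overline\Omega$. Thus:

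$(*)$ A connected subset of $\mathcal T$ that contains $c$ and is not contained in $\overline\Omega$ contains an iterated preimage of the fixed point $\alpha$.

By (F6), the angles of $x$ and of $r_P$ give characteristic ray pairs. They land at points $a$ and $\zeta$ of the arc $(0,c)\subset\mathcal T$. The point $c$ is an endpoint of $\mathcal T$, and the part of $\mathcal T$ cut off at $\zeta$ is the arc $[\zeta,c]=\mathcal T\cap\overline\Omega$.

As $P$ is primitive, exactly two rays land at $\zeta$. Hence $a\in(0,\zeta)$, and $\zeta$ is not a branch point of $\mathcal T$. Choose $b\in(a,\zeta)$ so that $J=(b,c]$ contains no branch point of $\mathcal T$.

By $(*)$, for all large $n$ the connected set $f^n(J)$ contains $\alpha$. It also contains $f^n(c)$. The union of these sets is therefore a connected subset of $\mathcal T$ containing the whole critical orbit, so it equals $\mathcal T$.

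Let $N$ be minimal such that $f^N(J)$ meets $O$, and take $u\in J$ with $f^N(u)\in O$. No point $f^i(u)$ with $i\ge1$ lies in $J$. For $i<N$ this follows from minimality. For $i\ge N$ it holds because $J$ contains no branch point.

Consider the two adjacent rays at $u$ that bound the sector containing $c$. This sector meets $\mathcal T$ exactly in $(u,c]$. So it contains neither $0$ nor any forward image of $u$, and the pair is characteristic.

By (F6), the parameter rays with the same angles land at a Misiurewicz point $y\prec r_P$. These angles lie between those of $x$, because $u\in(a,c)$. Hence $x\prec y$.

After $N$ doublings these angles belong to the orbit portrait of our corner, which precedes $y$. By (F7), the critical orbit of $f_y$ lands on a cycle with exactly $v$ rays per point. So $y$ has valence $v$. ∎

## 4. The structure of a branch

### States

Let $m$ be a Misiurewicz point of valence at least 2. Let $M_G$ be the smallest copy that contains $m$ and of which $m$ is not a tip. The *state* of $m$, and of every branch at $m$, is
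$$(w,S),\qquad S=B(\tau_G^{-1}m),\qquad w=\sigma(G)\setminus S.$$

By (1), $B(m)$ is the union of $S$ and the support of $w$. If $m$ is a branch point, its valence belongs to $S$ by Lemma 2(a).

For any component $G$, prime $P$ and tip $t$, the definition gives
$$\text{the state of }\tau_{G*P}(t)\text{ is }(\sigma(G)\setminus S',\,S'),\quad\text{where }S'=B(P)\cup B(t).\tag{2}$$

Fix a branch $U$ at $m$, with $G,w,S$ as in the definition. Factor $G=P_1*\dots*P_k$ into primes. Put $G_i=P_1*\dots*P_i$, $Y_i=M_{G_i}$ and $\tau_i=\tau_{G_i}$, with $Y_0=M$.

Let $j$ be the largest index with $B(P_j)\not\subset S$. If there is none, let $j=0$; this happens exactly when $w$ is empty. Then
$$B(\tau_i^{-1}m)=S,\qquad \sigma(G_i)\setminus S=w\qquad(j\le i\le k).\tag{3}$$

### Beads and the trunk

A *bead* of $U$ is a copy that is maximal among the copies contained in $U$. Beads are pairwise disjoint.

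A copy that meets $U$ without being contained in $U$ contains $m$, and not as a tip. So it is one of the $Y_i$. Hence the beads contain every point of $U$ that lies in infinitely many copies. They also contain the closure of every hyperbolic component $K$ that meets $U$, because $M_K\subset W(K)\subset U$.

Beads are primitive. Indeed, if a bead were a satellite copy attached to $K$, then $M_K\subset U$ would be a larger copy.

The *trunk* of $U$ is
$$T=\{x\in U\cap Y_j:\ x\text{ is straight over }m\}.$$
If $m\prec x\prec y$ and $y\in T$, then $x\in T$. We use the following terms.

- A *trunk bead* is a bead whose root lies in $T$.
- An *exit* is a tip of $Y_j$ lying in $T$. Exits are maximal in $T$.
- A *fork* is a branch point in $T$ that is not an exit.
- The *vertices* are the roots of trunk beads, the forks and the exits. They form a countable set.

The smallest copy strictly containing a trunk bead $X$ is some $Y_i$ with $i\ge j$. By (3) and straightness,
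$$X=M_{G_i*P},\quad\text{where }j\le i\le k,\ P\text{ is a primitive prime, and }B(P)=S.\tag{4}$$

**Lemma 4.**

(a) *Forks have valence in $S$. Forks and exits lie in no bead.*

(b) *Let $y$ be a vertex and $m\preceq x\prec y$. Strictly between $x$ and $y$ there are a root of a trunk bead and, for each $v\in S$, a fork of valence $v$.*

(c) *The branch $U$, and every branch at a fork, contains an exit. Every vertex precedes or equals an exit.*

(d) *Two distinct exits lie in different branches at some fork.*

*Proof.* (a) A fork $x$ is not a tip of $Y_j$. So it has the same valence as $\tau_j^{-1}x$, and this valence belongs to $B(\tau_j^{-1}x)=S$.

If $x$ lay in a bead $X$, Lemma 2(e) would give $x=\tau_X(-2)$, which has valence 2. An exit lies in no copy smaller than $Y_j$, and hence in no bead.

(b) By (F5) there is a root $r$ with $x\prec r\prec y$. It lies in a trunk bead $X_1$. We have $y\notin X_1$, by (a) and the disjointness of beads. Lemma 2(e) gives $x\prec\tau_{X_1}(-2)\prec y$.

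Repeat this with $\tau_{X_1}(-2)$ in place of $x$. We obtain a trunk bead $X$ lying in the branch at $\tau_{X_1}(-2)$, with $x\prec r_X\prec y$.

Write $X$ as in (4). Since $m\preceq x\prec r_X$, we have $x\in Y_i$. Apply Lemma 3 to $P$ and $\tau_i^{-1}x$, and map the resulting point by $\tau_i$. This gives a fork of valence $v$ between $x$ and $r_X$.

(c) Let $x$ be $m$, a fork, or the point $\tau_X(-2)$ of a trunk bead $X$. Then $x$ is straight over $m$, lies in $Y_j$, and is not a tip of $Y_j$. Apply Lemma 2(d) at $\tau_j^{-1}x$ and map by $\tau_j$. This gives an exit in every branch at $x$.

(d) Apply (F2). If the exits lay in different limbs of one component, one of these limbs would be rooted at a corner. That corner would separate the two exits, so it would lie in $U$. This contradicts straightness.

So the exits lie in different branches at a branch point. This point lies in $U$ and precedes an exit, so it is a fork. ∎

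### Children

The *children* of $U$ are the following branches:

- *Side children:* the unique branch at $\tau_X(t)$, for each trunk bead $X$ and each tip $t\ne-2$.
- *End children:* the branches at the exits.

**Lemma 5.**

(a) *The side child at $\tau_X(t)$ has state $(w\setminus B(t),\,S\cup B(t))$.*

(b) *If $w$ is empty, there are no end children. Otherwise write $w=w^-\lambda$, where the last letter $\lambda$ has support $A$. Every exit has state $(w^-,S\cup A)$. Its valence is 2 if $\lambda=[A]$, and $q$ if $\lambda=\langle q\rangle$.*

(c) *The children are disjoint from one another and from the trunk beads. The remaining beads of $U$ are exactly the beads of its children.*

(d) *Every bead of $U$ is a trunk bead of a unique descendant of $U$, counting $U$ itself as a descendant.*

*Proof.* (a) Combine (2), (3) and (4).

(b) If $j=0$, the exits are tips of $M$. If $j\ge1$, then $\lambda=\ell(P_j)\setminus S$ and $w^-=\sigma(G_{j-1})\setminus(S\cup B(P_j))$. An exit has the form $\tau_j(t)$ with $B(t)=S$. Apply (2) and (F3).

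(c) Side children miss $T$ by Lemma 2(c). End children miss $T$ because they miss $Y_j$.

The base point of a child is either a tip of a bead or in no bead. So a bead that meets a child is contained in it. Hence children miss the trunk beads, and no child contains the base point of another. This gives disjointness.

It remains to place each non-trunk bead $X$ in a child. If $r_X$ is straight over $m$, put $X_1=X$. Otherwise let $r$ be the first corner between $m$ and $r_X$, and let $X_1$ be the bead containing $r$. Since $X_1$ is primitive, in both cases $r_{X_1}$ is straight over $m$.

If $r_{X_1}\notin Y_j$, then $\rho_{Y_j}(r_{X_1})$ is an exit, and $X$ lies in an end child. Otherwise $X_1$ is a trunk bead different from $X$. Then $X$ lies in the branch at a tip $\tau_{X_1}(t)$ preceded by the corner $r$. So $t\ne-2$, and this branch is a side child.

(d) Follow the successive children containing a given bead $X$. Each step into a side child passes a new corner preceding $r_X$ and does not lengthen the word. Each step into an end child shortens the word. By Lemma 2(b), the process stops. ∎

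## 5. Construction of the homeomorphisms

**Proposition 6.** *Let $U,U'$ be branches at $m,m'$ with the same state. There is a homeomorphism $\overline U\to\overline{U'}$ that sends $m$ to $m'$ and maps each bead $X$ onto a bead $X'$ by $\tau_{X'}\tau_X^{-1}$.*

*Proof.* **Step 1: matching the trunks.** Color each vertex other than an exit by "bead" or, for a fork, by its valence. We construct an order isomorphism between the vertex sets of $U$ and $U'$ that preserves exits and colors.

Let $e$ be an exit, and let $x\prec e$ be $m$ or a fork. By Lemma 4(a,b), the vertices strictly between $x$ and $e$ form a countable chain without endpoints. Its set of colors is $\{\text{bead}\}\cup S$, and every color is dense. By Cantor's back-and-forth argument, any two such colored chains are isomorphic.

Start by choosing one exit in each branch and matching the chains below them. Suppose that an isomorphism $\varphi$ has been constructed between the vertices at or below finite sets $F,F'$ of exits. Let $e\notin F$ be another exit.

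By Lemma 4(d), $e$ splits from each member of $F$ at a fork. Let $x$ be the greatest of these forks. The branch at $x$ containing $e$ misses $F$.

Two distinct exits above $x$ lie in the same branch at $x$ exactly when some vertex $u\succ x$ precedes both. So the number of branches at $x$ meeting $F$ equals the number of branches at $\varphi(x)$ meeting $F'$. The two forks have the same valence. Hence some branch at $\varphi(x)$ misses $F'$, and by Lemma 4(c) it contains an exit $e'$.

Extend $\varphi$ by sending $e$ to $e'$ and matching the chain between $x$ and $e$ with the chain between $\varphi(x)$ and $e'$. Alternate between the two branches so as to exhaust both sets of exits. By Lemma 4(c), this exhausts the vertices.

**Step 2: matching all beads.** If Step 1 matches trunk beads $X$ and $X'$, match the side children at $\tau_X(t)$ and $\tau_{X'}(t)$. At matched exits, match the end children by any bijection. By Lemma 5(a,b), this is possible, and matched children have equal states.

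Repeat Step 1 for every matched pair of children, and continue inductively. By Lemma 5(c,d), we obtain a bijection $X\mapsto X'$ between all beads of $U$ and all beads of $U'$.

Let $Z$ and $Z'$ be the unions of these beads. Define $h:Z\to Z'$ by $h|_X=\tau_{X'}\tau_X^{-1}$. We claim that for every bead $X$,
$$h\circ\rho_X=\rho_{X'}\circ h\quad\text{on }Z.\tag{5}$$

This is clear on $X$. On another bead $X_1$, the map $\rho_X$ is constant. Let $V$ be the last descendant containing both beads. There are three cases.

- $X$ lies in a child of $V$. This child does not contain $X_1$, so $\rho_X(X_1)=r_X$.
- $X$ is a trunk bead of $V$, and $X_1$ lies in the side child at $\tau_X(t)$. Then $\rho_X(X_1)=\tau_X(t)$.
- $X$ is a trunk bead of $V$, and $X_1$ lies in none of its side children. Then $X_1$ equals another trunk bead, or lies in a child attached to another trunk bead or to an exit. Let $u$ be the corresponding vertex. By Lemma 2(e), $\rho_X(X_1)=\rho_X(u)$ equals $\tau_X(-2)$ if $r_X\prec u$, and $r_X$ otherwise.

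The matching preserves all these data, which proves (5).

**Step 3: extension.** Consider the continuous map
$$\Phi:\overline U\to\prod_{X\text{ bead of }U}X,\qquad \Phi(y)=(\rho_X(y))_X .$$
We show that it is injective. Let $y_1\ne y_2$.

Suppose a root $r$ separates them. It lies in some bead $X$. For every $y$ we have $r\prec y$ if and only if $r\prec\rho_X(y)$. Thus $\rho_X(y_1)\ne\rho_X(y_2)$.

Suppose $y_1$ lies in infinitely many copies. Then it lies in a bead $X$ and is neither its root nor a tip. So $\rho_X^{-1}(y_1)=\{y_1\}$.

In the remaining case, (F5) places both points in the closure of one hyperbolic component. They then lie in one bead $X$, on which $\rho_X$ is the identity.

Thus $\Phi$ is an embedding of the compact set $\overline U$.

Next, $Z$ is dense in $\overline U$. By (F5), a point of $U\setminus Z$ is separated from every other point by a root, so it lies in $\partial M$. It is therefore a limit of centers, and the centers in $U$ belong to $Z$.

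The same statements hold for $U'$, with embedding $\Phi'$. The product $\Psi$ of the maps $h|_X$ is a homeomorphism between the two product spaces. By (5), $\Psi\Phi=\Phi'h$ on $Z$. Taking closures gives $\Psi\Phi(\overline U)=\Phi'(\overline{U'})$.

So $\Phi'^{-1}\Psi\Phi$ is a homeomorphism extending $h$. It sends $m$ to $m'$, because $\Phi(m)=(r_X)_X$ and $\Phi'(m')=(r_{X'})_{X'}$. ∎

This proves sufficiency in Theorem B.

### Sufficiency in Theorem A

We use an elementary gluing principle. Suppose each of two compact sets consists of a compact core and a sequence of continua, each attached to the core at one point. Suppose these continua are disjoint off the core and their diameters tend to zero. Then compatible homeomorphisms of the cores and of the attached continua combine to a homeomorphism.

Let $\sigma(H)=\sigma(H')$, and fix $p/q$ with $q\ge2$. The limb $L_{p/q}(H)$ consists of the copy $X=M_{H*P_{p/q}}$ and $q-1$ branches at each tip $\tau_X(t)$. By (2), the states of these branches depend only on $\sigma(H)$, $q$ and $t$.

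Map $X$ to $X'=M_{H'*P_{p/q}}$ by $\tau_{X'}\tau_X^{-1}$, and map the branches by Proposition 6. By (F4) and the gluing principle, this is a homeomorphism $L_{p/q}(H)\to L_{p/q}(H')$. It sends root to root and preserves multipliers.

Now map $\overline H$ to $\overline{H'}$ preserving the multiplier, and glue in the maps just constructed on all limbs. By (F1), the result is a homeomorphism $W(H)\to W(H')$. ∎

### Every reduced word occurs

It suffices to realize each letter by a prime, and then to tune these primes in order. The letter $\langle q\rangle$ is realized by $P_{1/q}$.

Every finite set $A\subset\{3,4,\dots\}$ equals $B(t)$ for some tip $t$. To see this, start from $t=-2$. Given $t$ and $q\ge3$, Lemma 2(d) at $\tau_{P_{1/q}}(t)$ gives a tip $t'$ with $B(t')=B(t)\cup\{q\}$.

If $B(t)=A$, the branch at $\tau_{P_{1/2}}(t)$ has $S=A$. It has a trunk bead by Lemma 4, and (4) gives a primitive prime $P$ with $B(P)=A$. Compare [DT, Theorem D]. ∎

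## 6. Topological invariance

A *piece* $E$ is a set $W(H)$ with base point $b=r_H$, or the closure of a branch at $m$ with base point $b=m$.

The set $(M\setminus E)\cup\{b\}$ is closed and connected, and meets $E$ only at $b$. So for $x\in E\setminus\{b\}$, the partitions of $E\setminus\{x\}$ into open sets correspond to those of $M\setminus\{x\}$. By Lemma 1, a homeomorphism of pieces that preserves base points therefore preserves $\prec$, the branch points other than the base point, and their valences.

**Lemma 7.** *Let $L,L'$ be limbs rooted at corners $r,r'$. If some homeomorphism $L\to L'$ sends $r$ to $r'$, then $B(r)=B(r')$.*

*Proof.* Call a branch point $s\in L$ *isolated* if there is $x\in L$ with $x\prec s$ and no branch point strictly between $x$ and $s$. We show that an integer $v\ge3$ belongs to $B(r)$ if and only if the following holds:

$(\dagger)$ For every branch point $m\in L$ there is a branch point $y\succ m$ of valence $v$ such that no isolated branch point $s$ satisfies $m\prec s\preceq y$.

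This condition depends only on the pointed space $(L,r)$, so the lemma will follow.

Suppose $v\in B(r)$, and let $m\in L$ be a branch point with state $(w,S)$. Then $S\ne\emptyset$, and $v$ lies in $S$ or in the support of $w$.

Start with a branch at $m$ and pass repeatedly to end children. By Lemma 5(b), we reach a branch whose state has $v$ in its second entry. Choose a fork $y$ of valence $v$ in its trunk.

Every branch point $s$ with $m\prec s\preceq y$ is a fork or an exit of one of the branches traversed. The states of all these branches have nonempty second entry. By Lemma 4(b), $s$ is not isolated. So $(\dagger)$ holds.

Now suppose $v\notin B(r)$. Let $X$ be the copy rooted at $r$, and let $m=\tau_X(-2)$. This is a branch point with $B(m)=B(r)$. Let $y\succ m$ be a branch point of valence $v$.

By Lemma 2(a), there is a corner between $m$ and $y$. Let $r_1$ be the last such corner, let $X_1$ be the copy rooted there, and put $s=\tau_{X_1}(-2)$. Then $s$ is a branch point, and Lemma 2(e) gives $m\prec s\preceq y$.

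The same lemma shows that no branch point lies strictly between $r_1$ and $s$. So $s$ is isolated, and $(\dagger)$ fails. ∎

**Proposition 8.** *Every homeomorphism $h:E\to E'$ of pieces maps hyperbolic components to hyperbolic components. On the boundary of each, it acts on internal angles by $\theta\mapsto\theta$ or by $\theta\mapsto-\theta$. It preserves base points, the order $\prec$, and straightness.*

*Proof.* Let $K\subset E$ be a hyperbolic component. By invariance of domain, $K'=h(K)$ is a component of the interior of $M$.

Choose two limbs of $K$ whose images miss the base point of $E'$. The images of these limbs without their roots satisfy the hypotheses of Lemma 1 with $C=\overline{K'}$. So $\overline{K'}$ contains a root or a Misiurewicz point. No root separates that point from a point of $K'$. By (F5), $K'$ is hyperbolic.

Let $\phi$ be the circle homeomorphism induced on internal angles. Each limb of $K$, without its root, is a component of $E\setminus\overline K$. So it is mapped onto a limb of $K'$, unless its root is mapped to $r_{K'}$. Hence all but finitely many limbs of $K$ are mapped, root to root, onto limbs with denominator at least 3.

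For such a pair of limbs, with denominators $q,q'\ge3$, Lemma 7 gives
$$B(K)\cup\{q\}=B(K')\cup\{q'\}.$$
Since $B(K')$ is finite, $q'=q$ for all large $q$.

Thus, for every large prime number $q$, the map $\phi$ permutes the set $\{1/q,\dots,(q-1)/q\}$, preserving or reversing its cyclic order. Such a permutation changes distances on the circle by at most $1/q$. Letting $q\to\infty$ shows that $\phi$ is an isometry.

This isometry preserves the unique longest gap of each of these finite sets. So it fixes the midpoint $0$ of that gap, and $\phi(\theta)=\pm\theta$.

It follows that $h(r_K)=r_{K'}$ and $h(W(K))=W(K')$. The base point is the only point of $E$ lying in no set $W(K)\setminus\{r_K\}$ with $K\subset E$; for a branch, this follows from (F5). So $h$ preserves base points, and hence $\prec$.

Every corner in $E$ other than the base point is the root of a limb of some $K\subset E$. These corners are preserved, and so is straightness. ∎

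### Necessity in Theorem B

We recover the state $(w,S)$ of a branch $U$ at $m$ from data that homeomorphisms preserve by Proposition 8.

First,
$$v\in S\iff\text{for every }y\in U\text{ there is a branch point of valence }v\text{ strictly between }m\text{ and }y.\tag{6}$$

For "$\Leftarrow$", take $y$ to be an exit and use Lemma 4(a).

For "$\Rightarrow$", (F5) gives a root between $m$ and $y$. It lies in a bead, which is a trunk bead or lies in a child. In either case some vertex precedes $y$. Now apply Lemma 4(b).

Next, the trunk $T$ is the set of $x\in U$ that are straight over $m$ and such that all branch points strictly between $m$ and $x$ have valence in $S$.

Points of $T$ have this property by Lemma 4(a). A straight point $x\in U\setminus T$ lies in an end child, at the exit $e=\rho_{Y_j}(x)$. By Lemma 5(b), and by (6) applied to this child, some branch point between $e$ and $x$ has valence outside $S$. This proves the description of $T$.

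The word $w$ is empty exactly when every point of $U$ that is straight over $m$ lies in $T$. Indeed, if $w$ is empty then $Y_j=M$. If it is not, Lemma 2(d) gives a straight point in an end child.

If $w$ is nonempty, the exits are precisely the points that occur as the greatest element of $T$ preceding some straight point of $U\setminus T$.

Now let $h:\overline U\to\overline{U'}$ be a homeomorphism, where $U'$ has state $(w',S')$. By the above, $S=S'$ and $h(T)=T'$, and $w$ is empty if and only if $w'$ is.

If the words are nonempty, $h$ maps an exit to an exit of the same valence, and an end child onto an end child. By induction on the length of $w$, these children have the same state.

By Lemma 5(b), that state and $S$ determine $w^-$ and the support of the last letter. The valence of the exit determines the kind of that letter. Hence $w=w'$. ∎

### Necessity in Theorem A

Let $h:W(H)\to W(H')$ be a homeomorphism. By Proposition 8, $h(H)=H'$. Choose $q\ge3$ outside $B(H)\cup B(H')$. Then $h$ maps $L_{1/q}(H)$ onto $L_{\pm1/q}(H')$.

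Let $X,X'$ be the copies rooted at the roots of these two limbs. By Lemma 2(e), $s=\tau_X(-2)$ is the least branch point that is straight over $r_X$. The same holds for $s'=\tau_{X'}(-2)$ and $r_{X'}$. So $h(s)=s'$, and $h$ maps a branch at $s$ onto a branch at $s'$.

By (2), these points have states $(\sigma(H),\{q\})$ and $(\sigma(H'),\{q\})$. Theorem B gives $\sigma(H)=\sigma(H')$. ∎

## 7. Proof of Theorem C

Sufficiency is [DS, §4], where the case $q=2$ is covered by the remark at the start of that section.

For necessity, put $G=H*P_{p/q}$ and $G'=H'*P_{p'/q'}$. Let $h:W(G)\to W(G')$ be a homeomorphism preserving periods. By Proposition 8, it preserves $\prec$ and sends $G$ to $G'$.

For a component $K$, let $\theta_K$ be the smaller angle of its root. Let $\nu(K)\in(\mathbb Z/2)^{\mathbb N}$ be the limit of the kneading sequences of the angles $\theta\searrow\theta_K$. We use three facts from [S3, §3]:

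- $\nu(K)$ starts with 1 and is periodic, with period dividing that of $K$.
- $\nu(K)$ determines the internal address of $K$.
- As $\theta$ varies, the $n$-th entry of its kneading sequence changes exactly at the angles of period dividing $n$.

Periodic parameter rays land in pairs of equal period, and these pairs do not cross. Counting the angles of period dividing $n$ in $(\theta_G,\theta_K]$ therefore gives, for $K\subset W(G)$,
$$\nu_n(K)-\nu_n(G)\equiv\#\{K_1:\ r_G\prec r_{K_1}\preceq r_K,\ \operatorname{per}(K_1)\mid n\}\pmod2 .$$

The right side is preserved by $h$. Hence the sequence $\delta=\nu(K)-\nu(h(K))$ does not depend on $K$. It is periodic, with period dividing $\operatorname{per}(K)$ for every $K\subset W(G)$.

Every large prime number $n$ occurs as such a period, because the interval between the two angles of $r_G$ contains an angle $a/(2^n-1)$. So $\delta$ is constant. Its first entry is $0$, so $\delta=0$.

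Thus $G$ and $G'$ have the same internal address. The address of $G$ is that of $H$ followed by the entry $q\operatorname{per}(H)$, and similarly for $G'$. Therefore $H$ and $H'$ have the same internal address, and $q=q'$. ∎

## References

[BD] B. Branner, A. Douady, *Surgery on complex polynomials*, in: Holomorphic Dynamics, Lecture Notes in Math. 1345, Springer, 1988.

[BF1] B. Branner, N. Fagella, *Homeomorphisms between limbs of the Mandelbrot set*, J. Geom. Anal. 9 (1999), 327–390.

[BF2] B. Branner, N. Fagella, *Extensions of homeomorphisms between limbs of the Mandelbrot set*, Conform. Geom. Dyn. 5 (2001), 100–139.

[CD] W. J. Charatonik, A. Dilks, *On self-homeomorphic spaces*, Topology Appl. 55 (1994).

[Do] A. Douady, *Algorithms for computing angles in the Mandelbrot set*, in: Chaotic Dynamics and Fractals, Academic Press, 1986.

[DH1] A. Douady, J. H. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. d'Orsay, 1984–85.

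[DH2] A. Douady, J. H. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985), 287–343.

[DS] D. Dudko, D. Schleicher, *Homeomorphisms between limbs of the Mandelbrot set*, Proc. Amer. Math. Soc. 140 (2012), 1947–1956; arXiv:1008.5355.

[DT] B. Duchesne, M. Tarocchi, *Homeomorphism types and groups of hyperbolic quadratic Julia sets*, arXiv:2612.13260.

[Du] D. Dudko, *The decoration theorem for Mandelbrot and Multibrot sets*, arXiv:1004.0633.

[Ha] P. Haïssinsky, *Modulation dans l'ensemble de Mandelbrot*, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.

[Hu] J. H. Hubbard, *Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz*, in: Topological Methods in Modern Mathematics, Publish or Perish, 1993.

[J] W. Jung, *Homeomorphisms of the Mandelbrot set*, arXiv:math/0312279.

[Lu] Y. Luo, *On the inhomogeneity of the Mandelbrot set*, arXiv:1808.10408.

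[M1] J. Milnor, *Periodic orbits, external rays and the Mandelbrot set: an expository account*, Astérisque 261 (2000).

[M2] J. Milnor, *Local connectivity of Julia sets: expository lectures*, arXiv:math/9207220.

[R] J. Riedl, *Arcs in Multibrot sets, locally connected Julia sets and their construction by quasiconformal surgery*, thesis, TU München, 2001.

[S1] D. Schleicher, *On fibers and local connectivity of Mandelbrot and Multibrot sets*, arXiv:math/9902155.

[S2] D. Schleicher, *On fibers and renormalization of Julia sets and Multibrot sets*, arXiv:math/9902156.

[S3] D. Schleicher, *Internal addresses of the Mandelbrot set and Galois groups of polynomials*, arXiv:math/9411238.

Theorem and section numbers refer to the arXiv versions where these are listed.
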